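\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title{Automorphism groups of $t$-designs with $\lambda=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k>t\ge2$ and $k\ge\lfloor(t+1)^2/4\rfloor$. Every finite group is the full automorphism group of infinitely many $t$--$(v,k,1)$-designs. This is deduced from an existence theorem for designs invariant under a permutation group that has many orbits of every type.
\end{abstract}

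\maketitle

\section{Introduction}

Frucht \cite{Fr} represented every finite group as the automorphism group of a graph. Mendelsohn \cite{Me} did the same with Steiner triple and quadruple systems. Babai \cite[p.~8]{Ba} and Kantor \cite{Ka2} used $2$--$(v,k,1)$-designs for which $k$ or $k-1$ is a prime power, and Babai conjectured that any $k\ge3$ would do \cite[Conjecture~2.8]{Ba}. Later, Doyen and Kantor \cite{DoK} obtained all large admissible $v$ when $k=3$, and Kantor \cite{Ka3} obtained every group of odd order as a subgroup for arbitrary $k$.

Those constructions start from projective or affine spaces, for which there is no substitute when $t$ is large. Keevash's theorem \cite{Ke1} provides $t$--$(v,k,1)$-designs for all $t$, but without prescribed symmetry; Chee \cite{Ch} obtains invariant packings that cover almost all $t$-sets. We know of no parameters with $t\ge4$ for which all groups have been shown to occur. We prove that, for each $t$, they occur for all but finitely many $k$:

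\begin{theorem}\label{main}
Let $k>t\ge2$ and $k\ge\lfloor(t+1)^2/4\rfloor$. There is an integer $M=M(t,k)$ such that, for each finite group $G$ and all sufficiently large $v\equiv k\pmod M$, some $t$--$(v,k,1)$-design ${\bf D}$ has $\Aut{\bf D}\cong G$.
\end{theorem}

For example, only $k=5$ is excluded when $t=4$. Once $t\ge4$, the usual divisibility conditions on $v$ are not enough (Remark~\ref{parity}).

We will prove more. A \emph{partial system} is a family of $k$-sets, called blocks, with no $t$-set in two of them. Its \emph{shadow} is the family of $t$-sets lying in blocks. An integer $v$ is \emph{admissible} if $\binom{k-i}{t-i}$ divides $\binom{v-i}{t-i}$ for $0\le i<t$.

\begin{theorem}\label{embed}
Let $k>t\ge2$, and let the finite group $G$ act on a finite set $V$, preserving a partial system on $V$. Assume that one of the following holds:
\begin{itemize}
\item[\rm(a)] $k\ge\lfloor(t+1)^2/4\rfloor$ and $v\equiv k\pmod{M(t,k)}$;
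\item[\rm(b)] $v$ is admissible, and either $(|G|,t!)=1$ or $t\le3$.
\end{itemize}
If $v$ is sufficiently large, then there is a $t$--$(v,k,1)$-design ${\bf D}$ whose points include $V$, such that $\Aut{\bf D}\cong G$ induces the given action on $V$, and the blocks of ${\bf D}$ with more than $t$ points in $V$ are exactly those of the partial system.
\end{theorem}

Theorem~\ref{main} is the case $V=\emptyset$ of (a). For $t=2$, part (b) gives the statement asked for at the end of \cite{Ka2}, with a bound on $v$ that depends on $k$ as well as $G$. Some lower bound on $k$ is needed in (a), and ours is exact for $t=4$ (Remark~\ref{small k}).

The main step concerns a given action of $G$ on a $v$-set $\Omega$. Call a $k$-set \emph{good} if its $G$-orbit is a partial system. The $G$-invariant designs on $\Omega$ are the $\{0,1\}$-solutions of the Kramer--Mesner equations \cite{KM}: there is one unknown for each orbit of good $k$-sets, and for each $t$-set the unknowns of the orbits covering it have sum $1$. Call $\Omega$ \emph{$a$-balanced} if, for every $H\le G$, the number of points with stabilizer exactly $H$ lies between $a^{-1}v^{1/|H|}$ and $av^{1/|H|}$. The model is the set of all functions from $G$ to a large set.

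\begin{theorem}\label{criterion}
Fix $k>t\ge2$, a finite group $G$ and $a\ge1$. A sufficiently large $a$-balanced $G$-set carries a $G$-invariant $t$--$(v,k,1)$-design if and only if these equations have a solution in integers.
\end{theorem}

The difficulty comes from $t$-sets with nontrivial stabilizers. The block on such a set is fixed by its stabilizer, so there is a design problem for each subgroup, and these problems interact. We treat them together using Burnside rings (Sections~\ref{formal} and~\ref{div}). Balance makes all types of $H$-invariant $t$-sets about equally numerous.

Sections~\ref{placing}--\ref{completing} follow the plan of Keevash's short proof of the existence of designs \cite{Ke2}, which builds on \cite{DP,GKLO}. The reserve, the decoders, the splitting and cancelling of blocks, and the regularization before an approximate packing all come from there; hinges appear in \cite{DKP}. The trades in Section~\ref{formal} resemble the valuation constructions of \cite{HKN}. The main new ingredients are the divisibility argument of Section~\ref{div} and the generating set of Section~\ref{reserve}. Unwanted automorphisms are removed in Section~\ref{full}.

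\medskip\noindent
\emph{Notation}: Groups act on the right, and $H_X$ is the set-stabilizer of $X$ in $H$. The \emph{type} of an $H$-orbit is its isomorphism class as an $H$-set. Images of a set under $G$ are called its \emph{conjugates}.

\section{Formal blocks}\label{formal}

Let $G$ act on $\Omega$. A \emph{formal $j$-set} is a pair $(H,X)$ with $X\subseteq\Omega$, $|X|=j$ and $H\le G_X$. Write $[H,X]$ for its $G$-conjugacy class, and $A_j=A_j(G,\Omega)$ for the free abelian group on these classes.

A finite $G$-set $I$ with a $G$-map $i\mapsto X_i$ to the $j$-subsets of $\Omega$ has the class $\sum[G_i,X_i]$, summed over orbit representatives. This determines $I$ and the map up to isomorphism, and every nonnegative element of $A_j$ arises in this way. In particular, we view a finite $G$-invariant family of $j$-sets as an element of $A_j$. If $X$ is finite and $G$-invariant, $\langle X\rangle\in A_t$ denotes the family of all its $t$-subsets.

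Passing from $I$ to the set of flags $(i,T)$, where $T\subseteq X_i$ and $|T|=t$, defines a homomorphism
\[
\partial\colon A_k\to A_t,\qquad \partial[H,B]=\sum_T\,[H_T,T].
\]
Here $T$ runs over representatives of the $H$-orbits of $t$-subsets of $B$. Put $\Lambda=\partial A_k$. If $\Phi\ge0$ and $\cT$ is a $G$-invariant family of $t$-sets, then
\begin{equation}\label{honest}
\partial\Phi=\cT\iff\Phi\text{ is a $G$-invariant partial system with shadow }\cT,
\end{equation}
since both sides say that $(i,T)\mapsto T$ is a bijection from the flags to $\cT$. Hence an integer solution of the Kramer--Mesner equations gives $\langle\Omega\rangle\in\Lambda$.

If $H\le G$, the natural map $A_j(H,\Omega)\to A_j(G,\Omega)$ commutes with $\partial$. We will therefore read identities between $H$-invariant families as identities for $G$.

For $K\le G_X$, the \emph{mark} of $I$ at $(K,X)$ is the number of $K$-fixed $i\in I$ with $X_i=X$. Marks are additive, and they determine the elements of $A_j$, since $A_j$ is a direct sum of Burnside rings. The mark of $\partial\Phi$ at $(K,T)$ is the sum of the marks of $\Phi$ at $(K,B)$ over the $K$-invariant $B\supseteq T$.

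\begin{lemma}\label{decoder}
There is an integer $N=N(t,k)>0$ with the following property. If a finite group $H$ acts on a $t$-set $T$, and acts trivially on a disjoint $(k+t)$-set $F$, then $N[H,T]\in\partial A_k(H,T\cup F)$.
\end{lemma}

\begin{proof}
Let $S\subseteq T$, $|S|=i$ and $K\le H_S$. For a $(k-i)$-set $Y\subseteq F$,
\[
\partial[K,S\cup Y]=\sum_{Z\subseteq Y,\ |Z|=t-i}[K,S\cup Z]+(\text{terms with fewer than $i$ points in }T).
\]
The inclusion matrix of $(t-i)$-subsets against $(k-i)$-subsets of $F$ has full row rank \cite{Go,Ka1}. By induction on $i$, some positive multiple of each $[K,S\cup Z]$ lies in the image of $\partial$, with a multiplier depending only on $t$, $k$ and $i$. Now take $i=t$.
\end{proof}

We also need two trades. Let $\mathcal E$ be a family of $t$-sets. For $w\subseteq\mathcal E$, a point $x$ and a $k$-set $B$, put
\[
w_x=\{E\in w\mid x\notin E\},\qquad B_w=\{(x,w_x)\mid x\in B\}.
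\]
Identify $x$ with $(x,\emptyset)$, so that $B_\emptyset=B$. Call $B_w$ \emph{even} or \emph{odd} according to $|w|$. If $E$ is a $t$-subset of $B$, then the points of $B_w$ over $E$ all lie in $B_{w'}$ if and only if $w\mathbin\triangle w'\subseteq\{E\}$. This justifies the following descriptions.

\smallskip
\emph{The cube on $B$.} Let $\mathcal E$ consist of all $t$-subsets of $B$. The even blocks and the odd blocks form two partial systems with the same shadow. The \emph{near block} $B_{\{E\}}$ meets $B$ in exactly $E$. Apart from $B$ and the near blocks, no block has $t$ points in $B$.

\smallskip
\emph{The hinge on $B,B'$.} Here $T=B\cap B'$ has size $t$, and $\mathcal E$ consists of the $t$-subsets of $B$ and of $B'$ other than $T$. One side consists of the even $B_w$ and the odd $B'_w$, and the other of the odd $B_w$ and the even $B'_w$. The two sides are partial systems with the same shadow. Only $B$ and $B'$ contain $T$, and every block meets $B\cup B'$ in a subset of $B$ or of $B'$.

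\smallskip
No choices were made. Thus \emph{a group leaving $B$ (and $B'$) invariant acts on the cube (or hinge) and preserves both of its partial systems.}

\section{Divisibility}\label{div}

For a finite group $H$, let $\mathbb U$ be an $H$-set with countably infinitely many orbits of each type. Call a finite $H$-set $X$ \emph{$(t,k)$-solvable} if, when $X$ is embedded in $\mathbb U$, we have $\langle X\rangle\in\Lambda=\partial A_k(H,\mathbb U)$. We allow $t=0$, in which case every $X$ is solvable. By Lemma~\ref{decoder}, $N$ annihilates $A_t/\Lambda$.

\begin{lemma}\label{invariance}
Suppose that the $H_S$-set $X-S$ is $(t-j,k-j)$-solvable for every $S\subseteq X$ of size $j$, $1\le j\le t$. Then the image of $\langle X\rangle$ in $A_t/\Lambda$ does not depend on the embedding of $X$ in $\mathbb U$.
\end{lemma}

\begin{proof}
Given an $H$-set $I$ as in Section~\ref{formal}, keep those $i$ with $S\subseteq X_i$, and delete $S$ from $X_i$. This defines a map $\lk_S$ to formal sets for $H_S$ on $\mathbb U-S$, and it commutes with $\partial$. By hypothesis, $\lk_S J$ is in the image of $\partial$ whenever $J\equiv\langle X\rangle\pmod\Lambda$ and $S\subseteq X$, $1\le|S|\le t$.

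Suppose that the terms of such a $J$ have at most $j\ge1$ points in $X$, and let $S$ be a $j$-subset of $X$. Then $\lk_SJ=\partial\Psi$ involves no point of $X$. After relabelling the other points used by $\Psi$, we may assume that $\Psi$ does not involve $X$ either. Adjoin $S$ to each term of $\Psi$, and subtract the boundary of the result from $J$. This removes the terms meeting $X$ in a conjugate of $S$, and the other terms it changes have fewer than $j$ points in $X$.

Repeating, we obtain $J\equiv\langle X\rangle$ supported on a finite invariant set $Y$ disjoint from $X$. If $X''\cong X$ is disjoint from $X\cup Y$, an automorphism of $\mathbb U$ interchanges $X$ and $X''$ and fixes $J$. Hence $\langle X''\rangle\equiv\langle X\rangle$. Any two embeddings can be compared with the same $X''$.
\end{proof}

\begin{prop}\label{solvable}
There is an integer $M=M(t,k)$ with the following property. Let $G$ be a finite group and $v_0\ge\lfloor(t+1)^2/4\rfloor$. Assume, for all $H\le G$ and $0\le i<t$, that
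\begin{itemize}
\item[$(*)$] every $H$-set of size $v_0-i$ with at most $t-i$ nontrivial orbits, each of length at most $i$, is $(t-i,k-i)$-solvable.
\end{itemize}
Then a $G$-set $X$ is $(t,k)$-solvable if $|X|\equiv v_0\pmod M$ and each type of nontrivial orbit occurs in $X$ a multiple of $M$ times.
\end{prop}

\begin{proof}
Choose $N$ in Lemma~\ref{decoder} to serve for all pairs $(t-i,k-i)$, and put $M_i=(N\,t!)^{t-i}$. Let $\mathcal X_i(M')$ consist of the $H$-sets $X$, for $H\le G$, such that $|X|\equiv v_0-i\pmod{M'}$ and each type of orbit of length greater than $\max(i,1)$ occurs a multiple of $M'$ times. We show by downward induction on $i$ that \emph{the members of $\mathcal X_i(M_i)$ are $(t-i,k-i)$-solvable.} We can then take $M=M_0$.

The case $i=t$ is trivial. Let $i<t$, fix $H$, and work with the parameters $(t-i,k-i)$. If $X\in\mathcal X_i(M_{i+1})$ and $S\subseteq X$ has size $j$, $1\le j\le t-i$, then the $H_S$-set $X-S$ lies in $\mathcal X_{i+j}(M_{i+j})$. By induction and Lemma~\ref{invariance}, the image $P(X)$ of $\langle X\rangle$ in $A_{t-i}/\Lambda$ depends only on the isomorphism class of $X$.

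Suppose that we add to a fixed set one of two alternative pieces in each of $t-i+1$ disjoint places. The alternating sum of $\langle X\rangle$ over the resulting sets $X$ is $0$, since every $(t-i)$-set misses one of the places. Thus, \emph{all $(t-i+1)$-fold differences of $P$ vanish}, as long as the sets involved lie in $\mathcal X_i(M_{i+1})$.

First let $E$ consist of $M_{i+1}$ copies of one orbit. By Newton's formula, $P(X+lE)-P(X)$ is a linear combination of the $\binom lj$, $1\le j\le t$, with coefficients in $A_{t-i}/\Lambda$. It vanishes when $l=N\,t!$. Hence $P(X)$ depends only on the orbit multiplicities of $X$ modulo $M_i$.

Now let $b=(b_\cO)$ be an integer vector indexed by the types of nontrivial orbits $\cO$ of length at most $i$. Let $X(b)$ be an $H$-set having, modulo $M_i$, exactly $b_\cO$ orbits of type $\cO$, exactly $v_0-i-\sum b_\cO|\cO|$ fixed points, and no other orbits. Every $H$-set in $\mathcal X_i(M_i)$ has this form. Increasing $b_\cO$ by $1$ trades $|\cO|$ fixed points for an orbit $\cO$, and we may choose $X(b)$ with as many fixed points as we wish. So all $(t-i+1)$-fold differences of $b\mapsto P(X(b))$ vanish.

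By Newton's formula again, this function is determined by its values at the $b\ge0$ with $\sum b_\cO\le t-i$. For these $b$ we have $\sum b_\cO|\cO|\le i(t-i)\le v_0-i$, so $X(b)$ can be chosen as in $(*)$. Therefore $P(X(b))=0$ for all $b$.
\end{proof}

\begin{coro}\label{omega}
There is a constant $a=a(t,k,G)$ such that, for each large $v$ as in Theorem~{\rm\ref{embed}}, some $a$-balanced $G$-set $\Omega$ of size $v$ has $\langle\Omega\rangle\in\partial A_k(G,\Omega)$.
\end{coro}

\begin{proof}
We first check $(*)$. In case (a) take $v_0=k$. Then each set in $(*)$ is a single block.

In case (b) take $v_0=v$. Since $v-i$ is admissible for $(t-i,k-i)$ and large, there are integer weights on the $(k-i)$-subsets of a $(v-i)$-set with total $1$ over each $(t-i)$-subset \cite{GJ,Wi}. This deals with trivial actions. The only other possibility is $t=3$, $i=2$, with one orbit of length $2$. That set can be partitioned into invariant sets of size $k-2\ge2$.

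For each conjugacy class of subgroups $H\ne1$, take $M\lceil v^{1/|H|}\rceil$ orbits with stabilizer $H$. Add a set $X_0$ of fewer than $M|G|$ fixed points so that the number of points still needed is divisible by $M|G|$, and complete $\Omega$ with regular orbits. Then $\Omega$ is $a$-balanced for a suitable $a$, and $|X_0|\equiv v_0\pmod M$.

Partition $\Omega-X_0$ into sets $X_1,X_2,\dots$, each consisting of $M$ orbits of one type. By inclusion--exclusion, $\langle\Omega\rangle$ is an integer combination of elements $\langle X\rangle$, where $X$ is the union of $X_0$ and at most $t$ other $X_j$. Each such $X$ is solvable by the proposition. Only finitely many isomorphism classes of $X$ occur, so the solutions need a bounded number of further orbits. These can be found in $\Omega$ when $v$ is large.
\end{proof}

\section{Placing gadgets}\label{placing}

In Sections~\ref{placing}--\ref{full} we fix $t,k,G,a$, and $\Omega$ is an $a$-balanced $G$-set of size $v\to\infty$. \emph{Implied constants depend only on $t,k,G,a$.} Let $\Omega_J$ be the set of points with stabilizer $J$, and put
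\[
n_H=v^{1/|H|},\qquad n=n_G .
\]
If $K$ has index $w$ in $H$, then $n_K=n_H^w$, and all but a proportion $o(1)$ of the points $x$ with $H_x=K$ lie in $\Omega_K$. Consequently, for $j\le k$ there are $\Theta(n_H^j)$ $H$-invariant $j$-sets of each isomorphism class, and $O(n_H^{j-s})$ of them contain a given $s$-set.

We use two measures of smallness, each with a fixed $\theta>0$.
\begin{itemize}
\item A $G$-invariant family $\cT$ of $t$-sets is \emph{$\theta$-thin} if, for all $J\le G$, $\emptyset\ne\Xi\subseteq G$ and $S\subseteq\Omega$, at most $\theta n_J$ points $x\in\Omega_J$ satisfy $S\cap x^\Xi=\emptyset$ and $S\cup x^\Xi\in\cT$.
\item A list of formal sets, of any sizes, is \emph{$\theta$-sparse} if, for all $H\le G$ and $S\subseteq\Omega$ with $|S|<t$, at most $\theta n_H^{t-|S|}$ entries have the form $(H,X)$ with $S\subseteq X$.
\end{itemize}
A $\theta$-sparse list remains $O(\theta)$-sparse if each entry $(H,X)$ is replaced by $O(1)$ conjugates of formal sets $(K,X')$ with $K\le H$ and $X'\subseteq X$.

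\begin{lemma}\label{thin sparse}
If $\cT$ is $\theta$-thin, the list of all formal $t$-sets $(H,T)$ with $T\in\cT$ is $O(\theta)$-sparse.
\end{lemma}

\begin{proof}
Fix $H$ and $S$. If $|S^H|\ge t$ there is at most one $T$. Otherwise $T=T_0\cup x^H$, where $T_0\supseteq S$ is $H$-invariant and does not contain $x$. If $|x^H|=w$, there are $O(n_H^{t-w-|S|})$ choices for $T_0$. Given $T_0$ and $J=G_x$, there are at most $\theta n_J\le\theta n_H^w$ choices for $x$.
\end{proof}

A \emph{gadget} consists of a subgroup $H\le G$, an $H$-set $\Gamma$, a nonempty $H$-invariant family of $k$-subsets of $\Gamma$ (its \emph{blocks}), and an $H$-invariant \emph{root} $P\subseteq\Gamma$ that is also an $H$-subset of $\Omega$. A $t$-subset of a block is \emph{new} if it does not lie in $P$. All our gadgets have at most $c_0$ points, where $c_0$ depends only on $k$.

Cubes and hinges are gadgets, with roots $B$ and $B\cup B'$. So is the \emph{decoder} $T\cup F$ of Lemma~\ref{decoder}, with root $T$ and all $k$-subsets as blocks.

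A \emph{placement} is an $H$-embedding of $\Gamma$ in $\Omega$ that is the identity on $P$, sends each $x\in\Gamma-P$ into $\Omega_{H_x}$, and sends the $H$-orbits in $\Gamma-P$ into distinct $G$-orbits not meeting $P$. We identify a placed gadget with its image.
\begin{itemize}
\item[(P1)] \emph{If $E$ is a new $t$-set, $g\in G$ and $E^g\subseteq\Gamma$, then $g\in H$.} For, $E$ contains a point $x$ with $G_x\le H$ and $x^G\cap\Gamma=x^H$. Hence the conjugates of the new $t$-sets form a family with class $\sum[H_E,E]$, summed over $H$-orbits. Also, an $H$-invariant block is good, with stabilizer $H$, if its $t$-subsets are new except for at most one whose stabilizer in $G$ is $H$.
\item[(P2)] \emph{If $\cT$ is $\theta$-thin, a uniformly random placement has a new $t$-set in $\cT$ with probability $O(\theta)$.} To see this, condition on all but one of the orbits in $\Gamma-P$, omitting one that meets the $t$-set.
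\item[(P3)] \emph{Any $s$ given points all lie in the image of $\Gamma-P$ with probability $O(n_H^{-s})$.} For, an orbit of length $w$ has $\Theta(n_H^w)$ possible images.
\end{itemize}
Call a list of gadgets \emph{$\theta$-sparse} if this holds for the list of pairs $(H,B\cap P)$, where $B$ ranges over the blocks of each gadget.

\begin{lemma}\label{greedy}
There is a constant $C=O(1)$ such that the following holds for fixed $0<\gamma\le1$, fixed $0<\theta\le\gamma^2/C$ and large $v$. Given a $\theta$-sparse list of gadgets, suppose that a proportion at least $\gamma$ of the placements of each one are designated as permitted. Then permitted placements can be chosen so that
\begin{itemize}
\item[\rm(i)] new $t$-sets of different gadgets are never conjugate;
\item[\rm(ii)] the conjugates of the new $t$-sets form an $O(\theta/\gamma)$-thin family; and
\item[\rm(iii)] the list of pairs $(H,B)$, with $B$ a placed block of a gadget with group $H$, is $O(\theta/\gamma)$-sparse.
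\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that all placements are uniformly random. Fix $H$ and a set $S$ with $|S|\le t$. Count the gadgets with group $H$ for which $S$ lies in a block and, if $|S|=t$, is new. For each $S_0\subseteq S$ with $|S_0|<t$, at most $\theta n_H^{t-|S_0|}$ gadgets have $S_0$ in a set $B\cap P$. By (P3), the expected count is $O(\theta n_H^{t-|S|})$.

In particular, any given $t$-set is conjugate to a new one $O(\theta)$ times in expectation. So each count in the definition of thinness has expectation $O(\theta n_J)$.

Now place the gadgets one at a time, uniformly among the permitted placements that maintain (i). Stop if the family in (ii) fails to be $C_1\theta/\gamma$-thin. Until then, (P2) leaves a proportion $\gamma-O(C_1\theta/\gamma)\ge\gamma/2$ of the placements available, provided that $C$ is large in terms of $C_1$. Hence all conditional probabilities are at most $2/\gamma$ times the uniform ones.

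Each gadget adds $O(1)$ to each count. If adapted random variables in $[0,c]$ have conditional expectations summing to at most $\mu$, then their sum exceeds $2\mu$ with probability at most $e^{-\mu/3c}$. We apply this with $\mu$ a constant multiple of $\theta n_J/\gamma$ or of $\theta n_H^{t-|S|}/\gamma$, where $|S|<t$. These are at least $\theta n$, and the number of counts is polynomial in $n$. Thus, for a suitable $C_1=O(1)$, with high probability the process does not stop and (ii) and (iii) hold.
\end{proof}

\section{A reserve}\label{reserve}

Fix a small constant $p>0$, and then a large constant $m$. Implied constants will not depend on $p$ or $m$. Divide the $G$-orbits of each type as evenly as possible among $m$ colours.

Choose a family $\mathcal C$ of multisets of $t$ colours, including each independently with probability $p$. By Chernoff's bound we can arrange the following, where $\gamma_1>0$ depends only on $p,t,k$.
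\begin{itemize}
\item For $1\le w\le t$ and each multiset $\sigma$ of $t-w$ colours, at most $2pm$ colours $c$ satisfy $\sigma+w\cdot c\in\mathcal C$.
\item For each set of at most $c_0$ colours, there are at least $\gamma_1m$ further colours $c$ such that $\mathcal C$ contains every $t$-multiset that involves $c$ and otherwise uses only the given colours.
\end{itemize}
The \emph{reserve} $R$ consists of the $t$-sets whose colour multisets lie in $\mathcal C$. It is $G$-invariant, and the first property shows that \emph{$R$ is $O(p)$-thin}. Using the second property on one orbit at a time, we find a constant $\gamma>0$ such that
\begin{equation}\label{extension}
\parbox{.82\linewidth}{\emph{for every gadget, a proportion at least $\gamma$ of the placements have all their new $t$-sets in $R$.}}
\end{equation}
A $k$-set is \emph{inside $R$} if all its $t$-subsets belong to $R$. Let $\Lambda_R$ be spanned by the $\partial[H,B]$ with $B$ inside $R$.

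\begin{lemma}\label{inside}
If $L\in\Lambda$ involves only $t$-sets in $R$, then $L\in\Lambda_R$.
\end{lemma}

\begin{proof}
For each class $\tau=[K,T]$, use \eqref{extension} to choose a $K$-invariant $k$-set $C\supset T$ whose other $t$-subsets lie in $R$. Put $\alpha(\tau)=[K,C]$, and extend $\alpha$ linearly. We claim that
\[
\partial[H,B]\equiv\partial\alpha(\partial[H,B])\pmod{\Lambda_R}
\]
for every formal $k$-set $(H,B)$.

Place the cube on $B$ with its new $t$-sets in $R$. We can also keep its non-root points away from the $G$-orbits meeting the sets $C$ chosen for the terms of $\partial[H,B]$. Modulo $\Lambda_R$, the cube expresses $\partial[H,B]$ as the sum of the $\partial[H_T,B_{\{T\}}]$, over $H$-orbits of $t$-sets $T\subset B$.

Write $\alpha[H_T,T]=[H_T,C]$ with $C$ the appropriate conjugate containing $T$. Then $B_{\{T\}}\cap C=T$. Place the hinge on these two blocks, with group $H_T$ and with its new $t$-sets in $R$. All its other blocks are inside $R$, so $\partial[H_T,B_{\{T\}}]\equiv\partial[H_T,C]$. This proves the claim.

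By linearity $L\equiv\partial\alpha(L)$, and the terms of $\alpha(L)$ are inside $R$.
\end{proof}

We next find a small generating set, using a version of the octahedra of \cite{GJ}. Let $Z,Z',Y$ be disjoint $H$-invariant sets with $|Z|+|Y|=k$, and let $z\mapsto z'$ be a colour-preserving $H$-bijection $Z\to Z'$. For $\epsilon\subseteq Z$ put $B(\epsilon)=(Z-\epsilon)\cup\epsilon'\cup Y$. Define
\[
\Pi_H(Z,Z';Y)=\sum_{\epsilon\ H\text{-invariant}}(-1)^{|\epsilon/H|}\,[H,B(\epsilon)],
\]
where $|\epsilon/H|$ is the number of $H$-orbits in $\epsilon$. We may think of this as the product of $Y$ and the differences $\cO-\cO'$ over the orbits $\cO\subseteq Z$.

Let $I_r$ be the $H$-set of chains $\emptyset=\epsilon_0\subsetneq\dots\subsetneq\epsilon_r\subseteq Z$, each mapped to $B(\epsilon_r)$, and put
\[
\Pi^*_H(Z,Z';Y)=\sum_{r\ge0}(-1)^rI_r .
\]
This is an instance of multiplicative induction in Burnside rings \cite{Dr}.

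\begin{lemma}\label{norm}
The terms of $\Pi_H^*-\Pi_H$ have the form $[K,B(\epsilon)]$ with $K$ a proper subgroup of $H$. If $|Z|>t$ then $\partial\Pi_H^*=0$. If $|Z|=t$ then $\partial\Pi_H^*$ does not depend on $Y$.
\end{lemma}

\begin{proof}
We work in $A_k(H,\Omega)$. Let $K\le H$. The alternating count of the $K$-fixed chains ending at a $K$-invariant $\epsilon$ is the M\"obius function of a Boolean lattice, namely $(-1)^{|\epsilon/K|}$. Taking $K=H$ gives the first assertion.

The mark of $\partial\Pi_H^*$ at $(K,T)$ is the sum of $(-1)^{|\epsilon/K|}$ over the $K$-invariant $\epsilon$ with $T\subseteq B(\epsilon)$. If $T$ misses $\cO\cup\cO'$ for some $K$-orbit $\cO\subseteq Z$, then adding or removing $\cO$ shows that the sum is $0$. Otherwise the $K$-invariant set $T$ contains $\cO$ or $\cO'$ for each $\cO$. This forces $|Z|\le t$, and if $|Z|=t$ it forces $T\cap Y=\emptyset$.
\end{proof}

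\begin{prop}\label{generators}
There are a constant $c=O(1)$ and an $O(p)$-sparse list $\cQ$ of formal $k$-sets such that
\begin{itemize}
\item[\rm(i)] each $t$-set lies in a conjugate of only $O(1)$ entries of $\cQ$; and
\item[\rm(ii)] every $G$-invariant family $L\subseteq R$ with $L\in\Lambda$ is the boundary of an integer combination of entries of $\cQ$, with coefficients in $[-c,c]$.
\end{itemize}
\end{prop}

\begin{proof}
The \emph{kind} of an $H$-orbit in $\Omega$ consists of its type and its colour. For each $H$, list the orbits of each kind in some order, and call two of them \emph{adjacent} if they are at most $2k$ places apart. The resulting graph has valency at most $4k$, and it stays connected when fewer than $2k$ vertices are deleted. Call $(Z,Z')$, with its bijection, \emph{short} if each orbit $\cO\subseteq Z$ is adjacent to $\cO'$.

\smallskip
\emph{The generators.} For each $H\le G$ we take
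\begin{itemize}
\item[(I)] one element $\Pi_H^*(Z,Z';Y)$ for each short $(Z,Z')$ with $|Z|=t$ and $Z\in R$, where $H$ is trivial on $Y$; and
\item[(II)] one element $\Pi_H(Z,Z';Y)$ for each short $(Z,Z')$ with $|Z|<t$ and each multiset of kinds of total length $k-|Z|$, where the orbits in $Y$ have those kinds.
\end{itemize}
To choose the sets $Y$, view each of these as a gadget with root $Z\cup Z'$ and blocks $B(\epsilon)$, $\epsilon\subseteq Z$.

If $S\subseteq B(\epsilon)-Y$, then shortness leaves $O(1)$ possibilities for the corresponding subset of $Z$. Moreover, $Z$ determines $Z'$ and the bijection up to $O(1)$ choices. By Lemma~\ref{thin sparse}, list (I) is $O(p)$-sparse, and we apply Lemma~\ref{greedy} to it with all placements permitted.

In list (II), only $O(m^kn_H^{t-1-|S|})$ gadgets with group $H$ have $S$ in some $B(\epsilon)-Y$. So this list is $\theta$-sparse for every fixed $\theta$. We apply Lemma~\ref{greedy} to it, permitting the placements with the required colours. They form a proportion at least $m^{-k}/2$.

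The terms of all the generators now form an $O(p)$-sparse list $\cQ_1$. Their $t$-subsets are new or lie in $R$, and so belong to an $O(p)$-thin family. A given $t$-set has the form $B(\epsilon)-Y$ for only $O(1)$ gadgets in (I). Together with Lemma~\ref{greedy}(i), this shows that $\cQ_1$ satisfies (i).

\smallskip
\emph{The boundaries of the generators span a group $\Lambda'$ containing $\Lambda_R$.} We show that $\partial\Pi_H(Z,Z';Y)\in\Lambda'$ whenever $Z\cup Y$ is inside $R$; the case $Z=\emptyset$ is what we want. We use induction on $|H|$ and, for each $H$, downward induction on $|Z|$. All the $B(\epsilon)$ are inside $R$, since they have the same colours. So Lemma~\ref{norm} and induction give $\partial\Pi_H\equiv\partial\Pi_H^*\pmod{\Lambda'}$. This settles the case $|Z|>t$.

Suppose that $|Z|\le t$. Write one factor $\cO-\cO'$ as a sum of differences along a path that avoids the other orbits in $Z\cup Z'\cup Y$. Do the same with the next factor in each resulting product, and so on. We may thus assume that $(Z,Z')$ is short.

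If $|Z|=t$, then $\partial\Pi_H^*$ is the boundary of a generator in (I), by Lemma~\ref{norm}. If $|Z|<t$, replacing an orbit of $Y$ by an unused orbit of the same kind changes $\Pi_H$ by a product with larger $Z$. Such replacements, passing through unused orbits if necessary, turn $\Pi_H$ into a generator in (II). This completes the induction.

\smallskip
\emph{The coefficients.} For each class $[K,T]$ occurring in the boundary of an entry of $\cQ_1$, place one decoder, using Lemmas~\ref{thin sparse} and~\ref{greedy}. Let $\cQ$ consist of $\cQ_1$ and the formal $k$-sets that Lemma~\ref{decoder} uses in these decoders. Then $\cQ$ is $O(p)$-sparse and satisfies (i).

Given $L$ as in (ii), Lemma~\ref{inside} lets us write $L=\partial\Phi$ with $\Phi$ a combination of generators. Reduce its coefficients modulo $N$ into $[0,N)$ to obtain $\Phi'$. Then $L-\partial\Phi'=Ny$, where $y$ is an integer combination of classes for which we placed decoders. By (i), the coefficients of $y$ are $O(1)$. The decoders express $Ny$ as a boundary with bounded coefficients.
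\end{proof}

\section{An absorber}\label{absorbing}

\begin{prop}\label{absorber}
Let $U_0$ be a $p$-thin family. There is an $O(p)$-thin family $W$, disjoint from $R\cup U_0$, such that $W\cup L$ is the shadow of a $G$-invariant partial system whenever $L\subseteq R$ is $G$-invariant and $L\in\Lambda$.
\end{prop}

\begin{proof}
Consider a placed cube on $(H,B)$. Let $e$ be the class of its even blocks other than $B$, let $o$ be the class of its odd blocks, and let $\nu$ be the class of its new $t$-sets. Then
\begin{equation}\label{positive}
\partial e=\nu,\qquad\partial o=\nu+\partial[H,B].
\end{equation}
The \emph{near terms} $b=[H_T,B_{\{T\}}]$ of $o$ correspond to the terms $\tau(b)=[H_T,T]$ of $\partial[H,B]$. Let $f$ be the sum of the remaining terms of $o$.

\smallskip
\emph{Construction.} For each entry $(H,B)$ of $\cQ$ take $c$ \emph{positive} cubes. For each entry also take $c$ sets of \emph{negative} cubes. Each such set has one cube for every way of assigning to each near term $b'$ a \emph{partner}: a near term $b$ of some positive cube, with $\tau(b)=\tau(b')$. By Proposition~\ref{generators}(i), there are $O(1)$ cubes for each entry. Place them all by Lemma~\ref{greedy}, with their new $t$-sets outside $R\cup U_0$. By (P2), at least half of the placements are permitted.

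Let $b'$ be a near term of a negative cube, with partner $b$. Represent these terms as $(K,C')$ and $(K,C)$, where both arise from the same $(K,T)$. Then $C\cap C'=T$. For, a further common point together with $t-1$ points of $T$ would contradict Lemma~\ref{greedy}(i). Take the hinge on $C,C'$ with group $K$.

Each near term is used $O(1)$ times, so by Lemma~\ref{greedy}(iii) the list of hinges is $O(p)$-sparse. Place them by Lemma~\ref{greedy}, avoiding $R\cup U_0$ and the conjugates of the new $t$-sets of the cubes.

Let $W$ consist of the conjugates of the new $t$-sets of all the cubes and hinges. It is $O(p)$-thin. By (P1) and Lemma~\ref{greedy}(i), its class is the sum of the classes of new $t$-sets of these gadgets.

\smallskip
\emph{Absorbing $L$.} For a hinge as above, let $h$ be the class of the blocks other than $C$ on the side of $C$. Define $h'$ in the same way for $C'$, and let $\nu'$ be the class of its new $t$-sets. Then
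\[
\partial h=\partial b'-\tau(b')+\nu',\qquad\partial h'=\partial b-\tau(b')+\nu'.
\]
For a negative cube on $(H,B)$, sum over its hinges and put $\nu^*=\nu+\sum\nu'$. By \eqref{positive},
\begin{equation}\label{negative}
\partial\Big(f+\sum h\Big)=\nu^*,\qquad\partial\Big(e+\sum(h'-b)\Big)=\nu^*-\partial[H,B].
\end{equation}
Let $\Psi$ be the sum of the elements $e$ of all positive cubes and the elements $f+\sum h$ of all negative cubes. Then $\Psi\ge0$ and $\partial\Psi=W$.

Write $L=\partial(\Phi^+-\Phi^-)$, where $\Phi^\pm\ge0$ use each entry of $\cQ$ at most $c$ times. Select distinct positive cubes for the summands of $\Phi^+$. Since $\partial\Phi^-\le\partial\Phi^+$, the terms of $\partial\Phi^-$, counted with multiplicity, can be given distinct partners in the selected cubes. For the summands of $\Phi^-$, select distinct negative cubes having exactly those partners.

In $\Psi$, replace $e$ by $o$ for each selected positive cube, and replace $f+\sum h$ by $e+\sum(h'-b)$ for each selected negative cube. The subtracted terms $b$ are distinct terms of the added elements $o$, so the result is nonnegative. Its boundary is $W+L$, by \eqref{positive} and \eqref{negative}. Now apply \eqref{honest}.
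\end{proof}

\section{Completing partial systems}\label{completing}

The next result contains Theorem~\ref{criterion}.

\begin{theorem}\label{completion}
There is a constant $\theta_0>0$, depending only on $t,k,G,a$, with the following property. If $v$ is large and $\langle\Omega\rangle\in\Lambda$, then every $G$-invariant partial system on $\Omega$ with $\theta_0$-thin shadow extends to a $G$-invariant $t$--$(v,k,1)$-design.
\end{theorem}

We use the case $\delta=1/2$ of a theorem of Ehard, Glock and Joos.

\begin{theorem}[{\cite[Theorem~1.2]{EGJ}}]\label{matching}
For $r\ge2$ there is an $\varepsilon>0$ such that the following holds for large $\Delta$. Consider an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$ and at most $\exp(\Delta^{\varepsilon^2})$ edges. Suppose that we are given at most $\exp(\Delta^{\varepsilon^2})$ nonnegative weight functions on the edges, each having total weight at least $\Delta^{3/2}$ times its maximum value. Then some matching receives a proportion $(1\pm\Delta^{-\varepsilon})/\Delta$ of the total weight of each function.
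\end{theorem}

\begin{proof}[Proof of Theorem~\ref{completion}]
Take $R$ and $\gamma$ from Section~\ref{reserve}, and choose $\theta_0$ small in terms of $p$ and $\gamma$. Let $U_0$ be the given shadow, and take $W$ from Proposition~\ref{absorber}. Then $U=R\cup W\cup U_0$ is $O(p)$-thin. Let $\cT$ consist of the $t$-sets not in $U$. A \emph{candidate} is a good $k$-set all of whose $t$-subsets lie in $\cT$. If a candidate $B$ contains $T$, then $G_T\le G_B$.

\smallskip
\emph{A fractional packing.} Let $d_H=\Theta(n_H^{k-t})$ be the number of $H$-invariant $(k-t)$-sets. Give each candidate $B$ the weight $1/d_{G_B}$.

Let $T\in\cT$ and $H=G_T$. For all but a proportion $o(1)$ of the $H$-invariant $(k-t)$-sets $Y$, the set $T\cup Y$ is a placement of a one-block gadget with root $T$. By (P1) and (P2), the candidates with stabilizer $H$ that contain $T$ have total weight $1-\delta_T$, where $0\le\delta_T=O(p)$.

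We correct this error using a decoder on $(H,T)$, placed uniformly at random subject to its new $t$-sets avoiding $U$. Its $H$-invariant blocks $B$ are candidates with stabilizer $H$. Taking marks at $H$ in Lemma~\ref{decoder}, we obtain bounded integers $c_B$ whose sum over the $B$ containing an $H$-invariant $t$-set is $N$ for $T$, and $0$ for every other such $t$-set. Add the expected value of $\delta_Tc_B/N$ to the weight of each $B$. Do this for every $T\in\cT$.

To bound the change at a candidate $B$ with stabilizer $H$, fix $S\subseteq B$. There are $O(n_H^{t-|S|})$ relevant sets $T$ with $T\cap B=S$. By (P3), each uses $B$ with probability $O(n_H^{-(k-|S|)})$. So the total change is $O(p/d_H)$.

Since $p$ is small, the new weight $x(B)$ lies in $[0,2/d_{G_B}]$. Averaging over $G$, we may assume that $x$ is $G$-invariant. For each $T\in\cT$, the candidates $B\supset T$ with $G_B=G_T$ now have total weight exactly $1$.

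The candidates containing a given set of more than $t$ points have total weight $O(1/n)$, since $O(n_H^{k-t-1})$ of them have stabilizer $H$. If $B\supset T$ and $G_B=H>G_T$, then $B$ contains the set $T^H$ of more than $t$ points. Therefore
\begin{equation}\label{fractional}
\sum_{B\supset T}x(B)=1+O(1/n),\qquad\sum_{B\supseteq T\cup T'}x(B)=O(1/n)\qquad(T\ne T'\text{ in }\cT).
\end{equation}

\smallskip
\emph{An approximate packing.} Form a hypergraph whose vertices are the $G$-orbits on $\cT$. Retain each orbit $B^G$ of candidates independently with probability $n^{1/2}x(B)$, and let it contribute an edge consisting of the orbits that it covers. By \eqref{fractional} and Chernoff's bound, we may assume that all degrees are $(1+o(1))n^{1/2}$ and all codegrees are at most $n^{1/5}$. Pad the edges with private vertices so that they all have size $\binom kt+1$.

Consider a triple $(J,\Xi,S)$ in the definition of thinness, with $|S|+|y^\Xi|=t$ for $y\in\Omega_J$. Let $X$ be the set of $y\in\Omega_J$ with $S\cup y^\Xi\in\cT$. Since $U$ is $O(p)$-thin, $|X|\ge n_J/2a$. Weight each edge by the number of $y\in X$ for which it covers $S\cup y^\Xi$. These weights are $O(1)$, and their total is $(1+o(1))n^{1/2}|X|$.

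Theorem~\ref{matching} now gives a matching that covers $S\cup y^\Xi$ for all but $o(n_J)$ of the $y\in X$, for all these triples at once. This matching is a $G$-invariant partial system with shadow in $\cT$. The uncovered part $\cT'$ of $\cT$ is $\theta$-thin for every fixed $\theta>0$.

\smallskip
\emph{Finishing.} For one $T$ in each $G$-orbit on $\cT'$, take the one-block gadget $T\cup Y$ with root $T$ and group $G_T$, acting trivially on $Y$. Permit the placements whose new $t$-sets lie in $R-U_0$. By \eqref{extension} and (P2), these form a proportion at least $\gamma/2$. Place the gadgets by Lemmas~\ref{thin sparse} and~\ref{greedy}. By (P1), the conjugates of the resulting blocks form a partial system that covers $\cT'$ and otherwise uses only $R-U_0$.

We have now extended the given system to a $G$-invariant partial system $\Phi$ whose uncovered $t$-sets are those of $W\cup L$, for some $L\subseteq R$. Proposition~\ref{absorber}, applied to the empty family, shows that $W\in\Lambda$. Hence $L=\langle\Omega\rangle-W-\partial\Phi\in\Lambda$, and the same proposition completes the design.
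\end{proof}

\section{The full automorphism group}\label{full}

\begin{lemma}\label{motion}
There is a constant $c_1>0$ such that every nontrivial automorphism of a large $t$--$(v,k,1)$-design moves at least $c_1v$ points.
\end{lemma}

\begin{proof}
Let $F$ be the set of fixed points, and let $x\notin F$. The block containing $x$ and $t-1$ given points of $F$ has a second point outside $F$. For otherwise it has at least $t$ fixed points and so is fixed, and then $x$ is fixed. Two points lie in $O(v^{t-2})$ blocks, so $\binom{|F|}{t-1}=O\big((v-|F|)v^{t-2}\big)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{embed}]
First enlarge $V$. For each $G$-orbit of uncovered $t$-sets $T\subseteq V$, add $k-t$ new orbits with stabilizer $G_T$. Let $Y$ contain one $G_T$-fixed point from each, and add the conjugates of $T\cup Y$ as blocks. This gives a $G$-invariant partial system $V^+$ covering every $t$-subset of $V$. Embed it equivariantly in the $G$-set $\Omega$ of Corollary~\ref{omega}, on which $G$ is faithful. It suffices to extend $V^+$ to a design on $\Omega$ with automorphism group $G$.

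\smallskip
\emph{Test pairs.} The set $\Omega_1$ of points with trivial stabilizer has $v-O(v^{1/2})$ members. Consider ordered pairs $(x,y)$ of points of $\Omega_1$ in different $G$-orbits. Say that a permutation $\sigma$ \emph{displaces} $(x,y)$ if $(x,y)^\sigma\notin(x,y)^G$.

If $\sigma\notin G$ is an automorphism of some $G$-invariant design on $\Omega$, then it displaces at least $c_1v^2/2$ pairs. For, given $x$, at most one $g\in G$ has $x^\sigma=x^g$. If there is none, all pairs $(x,y)$ are displaced. If there is one, apply Lemma~\ref{motion} to $\sigma g^{-1}$.

Select each pair independently with probability $v^{-1/2}$. Since $v!=\exp(o(v^{3/2}))$, Chernoff's bound provides a set $\mathcal I$ of pairs such that each point is in $O(v^{1/2})$ of them, and every permutation displacing at least $c_1v^2/2$ pairs displaces at least $c_1v^{3/2}/4$ members of $\mathcal I$.

\smallskip
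\emph{Switches.} The shadow of a cube is connected. It is also point-transitive, using the symmetric group of $B$ and the maps $w\mapsto w\mathbin\triangle u$. Take four cubes sharing one point $x$ and three more sharing one point $y$. Identify one further point of the first set of cubes with one further point of the second.

The even and the odd blocks of these seven cubes form two partial systems with no common block and with the same connected shadow. No block contains both $x$ and $y$. Comparing degrees shows that every automorphism of the shadow fixes $x$ and $y$. View this \emph{switch} as a gadget with trivial group and root $\{x,y\}$. All the $t$-sets in its shadow are new.

The list of switches, one for each $i=(x,y)\in\mathcal I$, is $\theta$-sparse for every fixed $\theta$. Place them by Lemma~\ref{greedy}, avoiding the shadow of $V^+$. Let $\Sigma_i$ be the shadow of the $i$th switch, and let $\Sigma_i^G$ be the union of its conjugates. The $|G|$ conjugates of one switch have disjoint point sets, and the families $\Sigma_i^G$ are pairwise disjoint.

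By Theorem~\ref{completion}, $V^+$ and the conjugates of all the even blocks extend to a $G$-invariant design. For $\xi\in\{0,1\}^{\mathcal I}$, form ${\bf D}_\xi$ by exchanging the even blocks on $\Sigma_i^G$ for the odd ones whenever $\xi_i=1$. Each ${\bf D}_\xi$ is a $G$-invariant design containing $V^+$.

\smallskip
\emph{Counting.} Suppose that $\sigma\notin G$ is an automorphism of at least one ${\bf D}_\xi$. Then it displaces $r\ge c_1v^{3/2}/4$ members $i=(x,y)$ of $\mathcal I$.

For each such $i$ there is a $T_i\in\Sigma_i$ with $T_i^\sigma\notin\Sigma_i^G$. For otherwise connectedness gives $\Sigma_i^\sigma=\Sigma_i^g$ for some $g\in G$, and then $\sigma g^{-1}$ fixes $x$ and $y$.

The block of ${\bf D}_\xi$ on $T_i$ determines $\xi_i$. The block on $T_i^\sigma$ depends on at most one coordinate $\xi_{j(i)}$, and $j(i)\ne i$. Hence, among those $\xi$ with $\sigma\in\Aut{\bf D}_\xi$, the coordinate $\xi_i$ is constant or is determined by $\xi_{j(i)}$. Discard one index from each cycle of the partial map $j$. At least $r/2$ coordinates remain, and they are determined by the others.

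Thus $\sigma$ preserves at most a proportion $2^{-r/2}$ of the ${\bf D}_\xi$. Since $v!\,2^{-c_1v^{3/2}/8}<1$, some ${\bf D}_\xi$ has no automorphism outside $G$.
\end{proof}

\section{Concluding remarks}

\begin{remark}\label{parity}
The congruence in Theorem~\ref{main} cannot be replaced by admissibility. \emph{If $k\equiv2\pmod4$ and $v$ is odd, then no group of order $4$ acts faithfully on a $4$--$(v,k,1)$-design.} For example, this applies to $k=6$ and the admissible integers $v\equiv27\pmod{720}$.

To see this, let $g$ be an involution interchanging $x$ and $y$. It acts on the derived $2$--$(v-2,k-2,1)$-design at $\{x,y\}$. A permutation of an $s$-set with sign $\eta$ has sign $\eta^s$ on unordered pairs. Since $k-2$ and $\binom{k-2}2$ are even, $g$ is even on the pairs within each fixed block, and on the pairs within any two blocks that it interchanges. So it is even on all pairs of the derived design, and hence on its $v-2$ points, as $v-2$ is odd. Thus every involution is odd on the original $v$ points. But every permutation group of order $4$ contains an even involution.
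\end{remark}

\begin{remark}\label{small k}
Suppose that $\ell=t-1$ is an odd prime and $t<k\le2t-3$. Then \emph{an automorphism $g$ of order $\ell$ of a $t$--$(v,k,1)$-design has fewer than $\ell$ fixed points.}

For, let $g$ have $f\ge\ell$ fixed points, and put $s=k-t+1$, so that $1<s<\ell$. The blocks on a $g$-invariant $\ell$-set $S$ partition the remaining points into $s$-sets. Any of these containing a fixed point is $g$-invariant, and so consists of fixed points. Taking $S$ to be a cycle of $g$ gives $s\mid f$, while taking $S$ to consist of fixed points gives $s\mid f-\ell$. This is impossible.

Hence the conclusion of Theorem~\ref{embed} fails for these $t$ and $k$, whatever $v$ is. For such $t$, the best lower bound on $k$ in part (a) lies between $2t-2$ and $\lfloor(t+1)^2/4\rfloor$. These agree when $t=4$.
\end{remark}

\begin{remark}
The bound on $k$ was used only to check $(*)$. Theorem~\ref{completion} and the argument of Section~\ref{full} hold for all $k>t\ge2$. They show that whenever a large balanced $G$-set carries an invariant design, it carries one whose full automorphism group is $G$. By Remark~\ref{small k}, some of the finitely many block sizes omitted for each $t$ would require actions that are not balanced. We have not determined which of them admit all finite groups; the first case is that of $4$--$(v,5,1)$-designs.
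\end{remark}

\end{document}
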